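\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}\newcommand{\bH}{\mathbf H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bra}[1]{\langle #1\rangle}
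\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Spc}{Spc}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\mot}{M}

\title{A thick subcategory theorem for phantom categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A phantom is a smooth and proper category whose noncommutative motive vanishes. We classify phantoms up to the operations of gluing and passing to semiorthogonal components, over an arbitrary rigid symmetric monoidal stable $\infty$-category $\cC$. The classes of phantoms closed under these operations are in bijection with the Thomason subsets of the Balmer spectrum of $\cC$, so the spectrum can be reconstructed from phantoms and their semiorthogonal decompositions. Over the $p$-local sphere spectrum, this gives smooth and proper ring spectra of every chromatic type and an analogue of the Hopkins--Smith theorem. The proof combines a necessary and sufficient criterion for one smooth and proper category to be built from another with a construction of phantoms with prescribed support.
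\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Efi23}, Efimov proves that every phantom over a field embeds into a proper dg category with a full exceptional collection. In other words, every phantom can be built from the point by first gluing and then taking a semiorthogonal component. In this paper, we determine exactly when one phantom can be built from another by these two operations, over any rigid base (Theorem \ref{intro:main}). The answer has the same form as the thick subcategory theorems of tensor triangular geometry, one categorical level higher.

To put the problem in context, let us recall some earlier work.
\begin{itemize}
\item The thick subcategories of finite $p$-local spectra form a chain indexed by chromatic type \cite{HS98}. The thick $\otimes$-ideals of perfect complexes on a quasi-compact and quasi-separated scheme are classified by their supports \cite{Tho97}. For any rigid tensor triangulated category $\cC$, the thick $\otimes$-ideals correspond to the Thomason subsets of the \textbf{Balmer spectrum} $\Spc\cC$ \cite{Bal05}.
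\item The first phantoms were constructed from surfaces of general type \cite{GO13,BGKS15}, and Krah found one on a rational surface \cite{Kra24}. There are now infinite families of pairwise inequivalent phantoms, both on a fixed rational surface \cite{MXY26} and on directed dg quivers with three vertices \cite{LS26}. These examples are defined over fields of characteristic zero.
\item Over a base scheme, a smooth and proper category has a support, namely the set of points with nonzero fiber. Belmans, Okawa and Ricolfi \cite{BOR} conjecture that nontriviality of a semiorthogonal decomposition in a smooth and proper family is an open and closed condition. If this were so, the support would carry no information over a connected base.
\end{itemize}

Fix a rigid symmetric monoidal stable $\infty$-category $\cC$, such as the perfect complexes on a scheme or the finite spectra. All categories below are $\cC$-linear; the precise conventions are in Section \ref{sec:prelim}. We call a smooth and proper category a \textbf{phantom} if its noncommutative motive is zero. Over a field, the nonzero ones are often called universal phantoms.

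\begin{definition}\label{def:thick}
A class $\mathfrak T$ of smooth and proper categories is \textbf{thick} if it contains $0$, is closed under equivalences, and has the following property: for every semiorthogonal decomposition $\cT=\bra{\cA,\cB}$ of a smooth and proper category, $\cT\in\mathfrak T$ if and only if $\cA,\cB\in\mathfrak T$.
\end{definition}

Phantoms form a thick class. Additive invariants cannot see anything inside this class, which leaves the following problem.

\begin{question}\label{q:main}
What are the thick classes of phantoms? In particular, when can one phantom be built from another, and which supports do phantoms have?
\end{question}

Our main result is a complete answer.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Taking supports gives an inclusion-preserving bijection
\[
\{\text{thick classes of $\cC$-linear phantoms}\}\ \xrightarrow{\ \sim\ }\ \{\text{Thomason subsets of }\Spc\cC\}.
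\]
\end{theorem}

Thick classes are not required to be closed under tensor products. In this respect, the resulting reconstruction of $\Spc\cC$ (Corollary \ref{cor:reconstruction}) resembles Matsui's spectrum of a triangulated category \cite{Mat21}.

\begin{example}[Example \ref{ex:bases}, Corollary \ref{cor:sphere}]\
\begin{enumerate}
\item Over a field, there is exactly one nonzero thick class of phantoms. For instance, every complex phantom is a semiorthogonal component of a category glued from copies of Krah's phantom.
\item Over the $p$-local sphere, the thick classes of phantoms form a strictly decreasing chain indexed by chromatic type. For every $n\geq0$, there is a smooth and proper $\mathbb E_1$-ring spectrum of type exactly $n$, with vanishing $K$-theory and topological Hochschild homology.
\end{enumerate}
\end{example}

The injectivity in Theorem \ref{intro:main} follows from a criterion that applies to all smooth and proper categories. A \textbf{$\cB$-tower} is a proper category with a semiorthogonal decomposition into finitely many copies of $\cB$.

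\begin{theorem}[Theorem \ref{thm:embedding}]\label{intro:embedding}
Let $\cA$ and $\cB$ be smooth and proper. Then $\cA$ is a semiorthogonal component of a $\cB$-tower if and only if $\Supp\cA\subset\Supp\cB$ and the motive of $\cA$ is a retract of a finite sum of copies of the motive of $\cB$.
\end{theorem}

For $\cC=\cB=\Perf k$ and a phantom $\cA$, this is Efimov's embedding theorem. As in \cite{Efi23}, we apply Thomason's theorem on dense subcategories to the diagonal bimodule. The remaining step turns a retract of a category into a semiorthogonal component of a gluing of two copies of it (Proposition \ref{prop:retract}). A special case of this step is the exceptional object in the ideal point gluing of two curves, due to Alexeev and Kuznetsov \cite{AK25}.

The surjectivity requires a supply of phantoms.

\begin{theorem}[Theorem \ref{thm:existence}]\label{intro:existence}
For every $K\in\cC$, there is a proper category with a full exceptional collection of length $6$ that contains six mutually orthogonal exceptional objects whose orthogonal complement is a phantom with support $\supp K$.
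\end{theorem}

Over a general base we cannot use genericity arguments, dimension counts or the Krull--Schmidt property. Instead, we write down a category in which the morphisms between certain objects are given by a product formula, and we cancel the unwanted morphisms by a single square-zero extension. The splittings that we need come from projectivity relative to an object, a notion from modular representation theory (cf.\ \cite{CP96}).

In Section \ref{sec:prelim}, we fix notation. Theorems \ref{intro:embedding} and \ref{intro:existence} are proved in Sections \ref{sec:embedding} and \ref{sec:existence}, which are independent of each other. In Section \ref{sec:applications}, we deduce the classification and specialize it to the sphere spectrum. We also adapt a construction of Orlov \cite{Orl16} to show that, over a noetherian ring, the phantoms of Theorem \ref{intro:existence} live on smooth projective schemes. For example, an exceptional collection over $\mathbb Z$ can fail to be full at exactly a prescribed finite set of primes. In particular, the conjecture of \cite{BOR} does not hold.

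\section{Linear categories and their supports}\label{sec:prelim}

Throughout, $\cC$ is a small idempotent complete stable symmetric monoidal $\infty$-category with unit $\one$. We assume that $\otimes$ is exact in each variable and that every object $c$ has a dual $c^\vee$. See \cite[Section 4]{HSS17} for generalities on categories that are linear over such a base.

\begin{notation}\label{not:basic}\
\begin{enumerate}
\item We write $\Spc\cC$ for the Balmer spectrum of the homotopy category and $\supp c\subset\Spc\cC$ for the support of an object. The sets $\supp c$ are exactly the closed subsets with quasi-compact complement, and their unions are the \textbf{Thomason subsets}. By rigidity, an object $c$ lies in the thick $\otimes$-ideal generated by a family $\{c_\lambda\}$ if and only if $\supp c\subset\bigcup_\lambda\supp c_\lambda$ \cite[Propositions 2.14 and 4.4, Theorem 4.10]{Bal05}.

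\item A \textbf{linear category} is a small idempotent complete stable $\infty$-category with an action of $\cC$ that is exact in each variable. Functors are exact and $\cC$-linear, and they form a stable $\infty$-category $\Fun(\cA,\cB)$. The morphism object $\hom(x,y)\in\Ind\cC$ is defined by $\Map(c,\hom(x,y))=\Map(c\otimes x,y)$. By rigidity, adjoints of linear functors are linear. The morphism objects in a limit of linear categories are the limits of the morphism objects.

\item A linear category $\cT$ is \textbf{proper} if $\hom(x,y)\in\cC$ for all $x,y$. In this case, a functor of the form $\hom(x,-)\otimes y$ is said to have \textbf{rank one}. A proper category $\cT$ is \textbf{smooth} if $\id_\cT$ lies in the thick subcategory of $\Fun(\cT,\cT)$ generated by the rank one functors. By composition, this thick subcategory is then all of $\Fun(\cT,\cT)$.

Only finitely many objects $x,y$ are needed to build $\id_\cT$. Their sum $G$ generates $\cT$ as a linear category, so $\cT\simeq\Perf\Lambda$ for the algebra $\Lambda=\hom(G,G)$. Our conditions say that $\Lambda$ is dualizable and is compact as a bimodule, so they agree with the usual ones.

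\item A \textbf{semiorthogonal decomposition} $\cT=\bra{\cA,\cB}$ consists of full linear subcategories with $\hom(\cB,\cA)=0$ such that every $x\in\cT$ fits in a triangle $b\to x\to a$ with $a\in\cA$ and $b\in\cB$.

\item An object $P$ of a proper category is \textbf{exceptional} if the unit $\one\to\hom(P,P)$ is an isomorphism. It suffices that $\hom(P,P)\cong\one$ abstractly: the unit axiom then gives the unit a one-sided inverse in the commutative ring of endomorphisms of $\one$. An exceptional collection $(P_n,\dots,P_1)$ satisfies $\hom(P_s,P_r)=0$ for $r>s$. It is full if and only if its right orthogonal is zero.

\item Mutations work as in \cite{Bon89}. Given a full exceptional collection $(P_n,\dots,P_1)$, let $S_s$ be the left mutation of $P_s$ through $P_{s+1},\dots,P_n$. Then $(S_1,\dots,S_n)$ is a full exceptional collection with $\hom(P_s,S_s)=\one$ and $\hom(P_r,S_s)=0$ for $r\ne s$. Hence every object $x$ has a finite filtration with graded pieces $\hom(P_s,x)\otimes S_s$.
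\end{enumerate}
\end{notation}

The following lemma is standard for dg categories (cf.\ \cite{LS14,Orl16}). We include a proof in our setting.

\begin{lemma}\label{lem:smooth}
Let $\cT$ be a proper category.
\begin{enumerate}
\item If $\cT=\bra{\cA,\cB}$, then $\cT$ is smooth if and only if $\cA$ and $\cB$ are smooth.
\item If $\cA$ is smooth and proper, then the image of a fully faithful functor $\cA\to\cT$ is a semiorthogonal component of $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\cT$ is smooth, and let $L$ be the projection onto either component. It is a Verdier quotient, so on ind-completions it has a linear right adjoint $\rho$ with $L\rho\simeq\id$. The operation $F\mapsto LF\rho$ takes the identity to the identity, and it takes $\hom(x,-)\otimes y$ to $\hom(Lx,-)\otimes Ly$. Thus the component is smooth.

Conversely, suppose that $\cA$ and $\cB$ are smooth. Let $R\to\id\to L$ be the triangle of projections onto $\cB$ and $\cA$, and let $\mathcal R\subset\Fun(\cT,\cT)$ be the thick subcategory generated by the rank one functors. Since $\hom(b,R-)=\hom(b,-)$ for $b\in\cB$ and $\cB$ is smooth, we have $FR\in\mathcal R$ for every functor $F\colon\cB\to\cT$. In particular, $\mathcal R$ contains $R$ and $\hom(a,R-)\otimes a'$ for $a,a'\in\cA$. Hence it contains $\hom(a,L-)\otimes a'$. As $\cA$ is smooth, it contains $L$, and therefore it contains $\id$.

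(ii) Let $\rho\colon\Ind\cT\to\Ind\cA$ be the right adjoint, and take $t\in\cT$. Then $\hom(x,\rho t)\in\cC$ for all $x\in\cA$. So every rank one endofunctor of $\cA$ sends $\rho t$ into $\cA$, and by smoothness the identity does too. Thus $\rho$ restricts to a right adjoint $\cT\to\cA$.
\end{proof}

\begin{definition}
Let $\cT$ be smooth and proper.
\begin{enumerate}
\item The \textbf{support} of $\cT$ is $\Supp\cT:=\bigcup_{x,y\in\cT}\supp\hom(x,y)$. It equals $\supp\hom(G,G)$ for any generator $G$.
\item The \textbf{motive} $\mot(\cT)$ is $\cT$ regarded as an object of the additive category whose objects are the smooth and proper categories and whose groups of morphisms are $K_0\Fun(\cA,\cB)$.
\item We call $\cT$ a \textbf{phantom} if $\mot(\cT)=0$, that is, if $[\id_\cT]=0$ in $K_0\Fun(\cT,\cT)$. The zero category counts as a phantom.
\end{enumerate}
\end{definition}

The unit and the evaluation map exhibit any object $x$ as a retract of $\hom(x,x)\otimes x$. Therefore,
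\begin{equation}\label{eq:supp}
\supp\hom(x,y)\subset\supp\hom(x,x)\cap\supp\hom(y,y).
\end{equation}
For a smooth and proper category $\cT=\bra{\cA,\cB}$, this inclusion and the triangle of projections give
\begin{equation}\label{eq:additive}
\Supp\cT=\Supp\cA\cup\Supp\cB,\qquad \mot(\cT)=\mot(\cA)\oplus\mot(\cB).
\end{equation}

\begin{construction}\label{con:comma}
Let $F\colon\cA\to\cT$ and $F'\colon\cB\to\cT$ be functors between proper categories. The \textbf{comma category} $(F\downarrow F')$ is the linear category of triples $(a,b,\alpha\colon Fa\to F'b)$. Its morphism objects are
\begin{equation}\label{eq:comma}
\hom\big((a,b,\alpha),(a',b',\alpha')\big)=\hom(a,a')\times_{\hom(Fa,F'b')}\hom(b,b').
\end{equation}
So it is proper, and the objects $(a,0,0)$ and $(0,b,0)$ give a semiorthogonal decomposition $(F\downarrow F')=\bra{\cA,\cB}$.

For an object $G\in\cB$, the \textbf{one-point extension} $\cB[G]$ is the comma category of triples $(V,M,\alpha\colon V\otimes G\to M)$ with $V\in\cC$ and $M\in\cB$. We regard $\cB$ as the subcategory of triples with $V=0$. For $P:=(\one,G,\id)$ and $M'\in\cB$, we have
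\[
\hom\big(P,(V,M,\alpha)\big)=V,\qquad \hom\big(M',(V,M,\alpha)\big)=\hom(M',M).
\]
Hence appending $P$ to a full exceptional collection of $\cB$ gives one of $\cB[G]$.
\end{construction}

\section{Retracts of towers and embeddings}\label{sec:embedding}

In this section, we prove Theorem \ref{intro:embedding}. We first show that $\cA$ is a retract of a $\cB$-tower, and then improve the retract to a fully faithful embedding.

\begin{lemma}\label{lem:dense}
Let $\cA$ and $\cB$ be smooth and proper, and let $\mathcal I\subset\Fun(\cA,\cA)$ consist of the functors that are equivalent to a composite $\cA\to\cD\to\cA$ with $\cD$ a $\cB$-tower. Then $\mathcal I$ is a triangulated subcategory. If $\Supp\cA\subset\Supp\cB$, then its thick closure is $\Fun(\cA,\cA)$.
\end{lemma}

\begin{proof}
Clearly $\mathcal I$ contains $0$ and is closed under shifts. Let $\eta\colon\Psi_1\Phi_1\to\Psi_2\Phi_2$ be a morphism between functors that factor through $\cB$-towers $\cD_1$ and $\cD_2$. The comma category $(\Psi_1\downarrow\Psi_2)=\bra{\cD_1,\cD_2}$ is a $\cB$-tower. The cofiber of $\eta$ is the composite of the functors
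\[
a\mapsto(\Phi_1a,\Phi_2a,\eta_a)\qquad\text{and}\qquad(d_1,d_2,\alpha)\mapsto\cofib\alpha,
\]
so it lies in $\mathcal I$.

Let $\mathfrak a$ be the set of $c\in\cC$ such that $\hom(x,-)\otimes c\otimes y$ lies in the thick closure of $\mathcal I$ for all $x,y\in\cA$. This is a thick $\otimes$-ideal. It contains $\hom(G,G)$ for a generator $G$ of $\cB$, since we can compose $\hom(x,-)\otimes G\colon\cA\to\cB$ with $\hom(G,-)\otimes y\colon\cB\to\cA$. If $\Supp\cA\subset\Supp\cB$, it follows that $\hom(y,y)\in\mathfrak a$ for all $y\in\cA$. As $y$ is a retract of $\hom(y,y)\otimes y$, the thick closure of $\mathcal I$ contains every rank one functor. We conclude by the smoothness of $\cA$.
\end{proof}

\begin{prop}\label{prop:retract}
Let $\Phi\colon\cA\to\cD$ and $\Psi\colon\cD\to\cA$ be functors between proper categories with $\Psi\Phi\simeq\id_\cA$. Then there are a proper category $\cT=\bra{\cD,\cD}$ and a fully faithful functor $\cA\to\cT$.
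\end{prop}

\begin{proof}
Fix an equivalence $\Psi\Phi\simeq\id$, and consider the three comma categories
\[
\cT_1=(\id_\cD\downarrow\Phi\Psi),\qquad \cT_2=(\Phi\Psi\downarrow\id_\cD),\qquad \cT_0=(\Psi\downarrow\Psi).
\]
Applying $\Psi$ to the structure morphisms defines functors $\cT_1\to\cT_0\leftarrow\cT_2$ over $\cD\times\cD$. Set $\cT:=\cT_1\times_{\cT_0}\cT_2$, which is proper. An object of $\cT$ is a pair $(d',d)$ together with morphisms $d'\to\Phi\Psi d$ and $\Phi\Psi d'\to d$ and a homotopy between their images under $\Psi$.

If $d'=0$ or $d=0$, these additional data form a contractible space. In each $\cT_k$, and hence in $\cT$, we have
\[
\hom\big((0,d),(e',e,\dots)\big)=\hom(d,e),\qquad \hom\big((d',d,\dots),(e',0)\big)=\hom(d',e').
\]
Every object fits in a triangle $(0,d)\to(d',d,\dots)\to(d',0)$. Thus $\cT=\bra{\cD,\cD}$.

The assignment $a\mapsto(\Phi a,\Phi a,\id)$ defines compatible functors to $\cT_1$, $\cT_2$ and $\cT_0$, hence a functor $\Theta\colon\cA\to\cT$. The functor $(d',d,\dots)\mapsto\Psi d$ is a left inverse of $\Theta$. So it suffices to show that it induces an isomorphism $\hom(\Theta a,\Theta a')\to\hom(a,a')$.

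Put $h=\hom(a,a')$, $H=\hom(\Phi a,\Phi a')$ and $t=\fib(\Psi\colon H\to h)$. Since $H\to h$ has a section, $t\to H$ is a split monomorphism. By \eqref{eq:comma}, the morphism objects between the images of $a$ and $a'$ are as follows.
\begin{itemize}
\item In $\cT_0$, it is $H\times_hH$.
\item In $\cT_1$, it is $H$, and the two components of its map to $H\times_hH$ are $\Phi\Psi$ and $\id$.
\item In $\cT_2$, it is $H$, and the two components are $\id$ and $\Phi\Psi$.
\end{itemize}
Taking fibers over $h$, we find that the fiber of $\hom(\Theta a,\Theta a')\to h$ is the pullback of a diagram $t\to t\oplus t\leftarrow t$. The endomorphism $\Phi\Psi$ of $H$ vanishes on $t$, so the two maps are $(0,\id)$ and $(\id,0)$. The pullback is therefore zero.
\end{proof}

\begin{theorem}\label{thm:embedding}
For smooth and proper categories $\cA$ and $\cB$, the following are equivalent:
\begin{enumerate}
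\item $\cA$ is equivalent to a semiorthogonal component of a $\cB$-tower.
\item $\cA$ belongs to every thick class that contains $\cB$.
\item $\Supp\cA\subset\Supp\cB$, and $\mot(\cA)$ is a retract of $\mot(\cB)^{\oplus n}$ for some $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
A $\cB$-tower is smooth by Lemma \ref{lem:smooth}, so (i) implies (ii). By \eqref{eq:additive}, the categories satisfying (iii) form a thick class containing $\cB$, so (ii) implies (iii).

Assume (iii). Every element of the Grothendieck group of a triangulated category is the class of an object. Hence there are functors $\Phi_k\colon\cA\to\cB$ and $\Psi_k\colon\cB\to\cA$ with $[\id_\cA]=\sum_{k=1}^n[\Psi_k\Phi_k]$. By Thomason's theorem \cite[Theorem 2.1]{Tho97}, an object of an essentially small triangulated category lies in a strictly full dense triangulated subcategory if and only if its class lies in the image of the Grothendieck group of that subcategory. Applying this to the subcategory $\mathcal I$ of Lemma \ref{lem:dense}, we obtain $\id_\cA\in\mathcal I$. By Proposition \ref{prop:retract}, $\cA$ embeds fully faithfully in a $\cB$-tower, and (i) follows from Lemma \ref{lem:smooth}(ii).
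\end{proof}

\section{Phantoms with prescribed support}\label{sec:existence}

In this section, we fix $K\in\cC$ and prove Theorem \ref{intro:existence}.

\begin{notation}\label{not:U}\
\begin{enumerate}
\item Put $K'=K\oplus K[1]$ and $U=(K'\otimes K'^\vee)^{\oplus5}$. Then $U^\vee\cong U$, $\supp U=\supp K$, and $[U]=0$ in $K_0(\cC)$.
\item The indices $i,j,l$ range over $\{0,1,\dots,6\}$, and $r,s$ range over $\{1,\dots,6\}$. Put
\[
V_s^j=\begin{cases}U\oplus\one&\text{if }j=s,\\ U&\text{if }j\neq s,\end{cases}
\qquad\qquad b_{sr}^{ji}=(V_s^j)^\vee\otimes V_r^i.
\]
\item We use $7\times7$ matrices of objects of $\cC$, with product $(XY)^{ji}=\bigoplus_lX^{jl}\otimes Y^{li}$ and identity matrix $I$. Put $H_s=b_{ss}$, and let $\overline H_s$ be the cofiber of the unit $I\to H_s$.
\item A morphism $f$ in $\cC$ is a \textbf{$U$-epimorphism} if $U\otimes f$ has a section. An object is a \textbf{multiple of $U$} if it is isomorphic to $U\otimes X$ for some $X\in\cC$.
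\end{enumerate}
\end{notation}

\begin{lemma}\label{lem:relative}\
\begin{enumerate}
\item Direct sums and tensor products of $U$-epimorphisms are $U$-epimorphisms. A $U$-epimorphism onto a multiple of $U$ has a section.
\item Every entry of $H_s\to\overline H_s$ is a $U$-epimorphism.
\item If $(j,i)\neq(0,0)$, then $(\overline H_1\overline H_2\cdots\overline H_6)^{ji}$ is a multiple of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first claim follows from $f\otimes g=(f\otimes\id)(\id\otimes g)$. For the second, morphisms $U\otimes X\to Y$ correspond to morphisms $X\to U^\vee\otimes Y$. Since $U^\vee\cong U$, every morphism out of $U\otimes X$ lifts along a $U$-epimorphism.

(ii) The off-diagonal entries are isomorphisms. For $V=V_s^j$, the unit $\one\to V^\vee\otimes V$ becomes a split monomorphism after tensoring with $V$, and hence after tensoring with its summand $U$.

(iii) If $l\neq l'$, then one of $V_s^l$ and $V_s^{l'}$ is $U$, so $\overline H_s^{ll'}=H_s^{ll'}$ is a multiple of $U$. So is $\overline H_s^{ss}\cong U\oplus U^\vee\oplus(U^\vee\otimes U)$. The entry in question is the sum of the objects $\bigotimes_s\overline H_s^{l_{s-1}l_s}$ over all sequences $j=l_0,l_1,\dots,l_6=i$. A nonconstant sequence gives a factor of the first kind. A constant sequence has value $j\neq0$ and gives the factor $\overline H_j^{jj}$.
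\end{proof}

\subsection{A category with computable morphisms}

\begin{construction}\label{con:B}
Put $\cB_6=\cC$, $P_6=\one$ and $E_j^6=V_6^j$. Given objects $E^{s+1}_j\in\cB_{s+1}$, set
\[
G_s=\bigoplus_l(V_s^l)^\vee\otimes E_l^{s+1},
\]
and let $\mathrm{ev}_j\colon V_s^j\otimes G_s\to E_j^{s+1}$ be the evaluation on the summand $l=j$ and zero on the other summands. For $s=5,4,3,2$, define
\[
\cB_s=\cB_{s+1}[G_s],\qquad P_s=(\one,G_s,\id),\qquad E_j^s=(V_s^j,E_j^{s+1},\mathrm{ev}_j).
\]
We write $\cB=\cB_2$ and $M_j=E_j^2$. Note that $G_1\in\cB$ is also defined. Let $\bH_s$ be the matrix with entries $\bH_s^{ji}=\hom(E_j^s,E_i^s)$, and let $\overline\bH_s$ be the cofiber of the unit $I\to\bH_s$.
\end{construction}

By Construction \ref{con:comma}, $(P_6,\dots,P_2)$ is a full exceptional collection of $\cB$, and $\hom(P_s,M_j)=V_s^j$. For $r>s\geq2$, we have
\begin{equation}\label{eq:blocks}
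\hom(P_r,P_s)=\hom(P_r,G_s)=\bigoplus_l(V_s^l)^\vee\otimes V_r^l.
\end{equation}
By the definition of $\mathrm{ev}_j$, the composition map $\hom(P_r,P_s)\otimes\hom(P_s,M_j)\to\hom(P_r,M_j)$ is the evaluation on the summand $l=j$ and is zero on the others.

We will repeatedly use the identification
\begin{equation}\label{eq:corner}
\hom(V_s^j\otimes G_s,E_i^{s+1})=(H_s\bH_{s+1})^{ji}.
\end{equation}
Under it, $\mathrm{ev}_j$ is the tensor product of the identities of $V_s^j$ and $E_j^{s+1}$. Consequently, the maps $H_s\to H_s\bH_{s+1}\leftarrow\bH_{s+1}$ given by composition with the morphisms $\mathrm{ev}$ are the insertions of units.

\begin{lemma}\label{lem:product}\
\begin{enumerate}
\item We have $\overline\bH_2\cong\overline H_2\overline H_3\cdots\overline H_6[-4]$.
\item There are $Y_1\in\cC$ and a morphism $y_1\colon G_1\to Y_1\otimes P_6$ such that, for all $j$ and $i$, the composite
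\[
\hom(V_1^j\otimes Y_1\otimes P_6,M_i)\xrightarrow{\ y_1^*\ }(H_1\bH_2)^{ji}\longrightarrow(\overline H_1\overline\bH_2)^{ji}
\]
is a $U$-epimorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $2\leq s\leq5$. By \eqref{eq:comma} and \eqref{eq:corner}, we have $\bH_s=H_s\times_{H_s\bH_{s+1}}\bH_{s+1}$. The unit $I\to\bH_s$ is induced by the commutative square that is the product of the two arrows $I\to H_s$ and $I\to\bH_{s+1}$. The total cofiber of this square is $\overline H_s\overline\bH_{s+1}$. Hence
\[
\overline\bH_s\cong\overline H_s\overline\bH_{s+1}[-1],
\]
and the boundary map $H_s\bH_{s+1}[-1]\to\bH_s$ followed by $\bH_s\to\overline\bH_s$ is, up to sign, the product of the two projections. Since $\bH_6=H_6$, this proves (i).

For (ii), we construct by descending induction on $s\geq2$ morphisms $E_j^s\to Y_s^j\otimes P_6$ such that all the induced maps
\[
\hom(Y_s^j\otimes P_6,E_i^s)\longrightarrow\overline\bH_s^{ji}
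\]
are $U$-epimorphisms. For $s=6$, take the identities and use Lemma \ref{lem:relative}(ii). Given such morphisms for $s+1$, tensor them with the objects $(V_s^l)^\vee$ and sum over $l$ to obtain $y_s\colon G_s\to Y_s\otimes P_6$. The induced map
\[
\hom(V_s^j\otimes Y_s\otimes P_6,E_i^{s+1})\longrightarrow(\overline H_s\overline\bH_{s+1})^{ji}
\]
is a sum of tensor products of $U$-epimorphisms, so it is a $U$-epimorphism. For $s=1$, this is the assertion.

For $s\geq2$, the triangle $V_s^j\otimes G_s\to V_s^j\otimes P_s\to(V_s^j,0,0)$ gives a morphism
\[
E_j^s\longrightarrow(V_s^j,0,0)\longrightarrow V_s^j\otimes G_s[1],
\]
which induces the above boundary map on $\hom(-,E_i^s)$. Composing it with $V_s^j\otimes y_s[1]$ completes the induction step.
\end{proof}

\subsection{A square-zero functor}

Put $T=\overline H_1\overline\bH_2$. Up to a shift, this matrix records the morphisms that we will have to cancel. By Lemmas \ref{lem:relative}(iii) and \ref{lem:product}(i), $T^{ji}$ is a multiple of $U$ for $(j,i)\neq(0,0)$.

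\begin{lemma}\label{lem:cones}
There are objects $A,B\in\cC$ and, for all $(j,i)\neq(0,0)$, morphisms
\[
f^{ji}\colon A\otimes b_{34}^{ji}\longrightarrow A\otimes b_{25}^{ji}
\qquad\text{with}\qquad
\cofib f^{ji}\cong T^{ji}\oplus(B\otimes b_{16}^{ji}).
\]
\end{lemma}

\begin{proof}
We compute in the commutative semiring of isomorphism classes of objects of $\cC$, and we write $x\leq y$ if $x$ is a direct summand of $y$. No cancellation will be used. Let $q$ be the class of $\one[1]$, and put $e=1+q$.

Since $U=5eKK'^\vee$, we can write $T^{ji}=e\tau^{ji}$ with $\tau^{ji}$ divisible by $K$. Let $D$ be the sum of the $\tau^{ji}$ over all $(j,i)\neq(0,0)$. From $K\leq KK^\vee K$ we get $5K\leq KU$, and hence $5D\leq DU$. Therefore
\begin{equation}\label{eq:dominate}
2D(2U+1)\leq5DU\leq DU^2.
\end{equation}
Set $A=2eD$, $B=e^2D$ and $Q=eDU^2$.

Fix $(j,i)\neq(0,0)$ and drop it from the notation. We have $b_{sr}=U^2+\sigma_{sr}$ with $\sigma_{sr}\leq2U+1$. Thus
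\[
Ab_{34}=2Q+e\mu',\qquad Ab_{25}=2Q+e\mu,\qquad T+Bb_{16}=e(Q+\nu),
\]
where $\mu'=2D\sigma_{34}$, $\mu=2D\sigma_{25}$ and $\nu=\tau+eD\sigma_{16}$. Both $q\mu'+\mu$ and $\nu$ are summands of $2eD(2U+1)$, so they are summands of $Q$ by \eqref{eq:dominate}. Write $Q=q\mu'+\mu+Q'$ and put $R=Q'+\nu$. Then $R\leq 2Q$, say $2Q=R+R'$.

Let $f$ be the identity on the common summand $R'$ and zero on the remaining summands. Its cofiber is
\[
q(R+e\mu')+(R+e\mu)=e(R+q\mu'+\mu)=e(Q+\nu).\qedhere
\]
\end{proof}

From now on, we write $\widetilde T^{ji}=T^{ji}\oplus(B\otimes b_{16}^{ji})$.

\begin{lemma}\label{lem:N}
There is a functor $N\colon\cB\to\cB$ with the following properties:
\begin{enumerate}
\item $N$ takes values in $\bra{P_5,P_4}$, and $NP_r=0$ for $r\geq4$. In particular, $N^2=0$.
\item $\hom(NM_j,M_i)\cong\widetilde T^{ji}$ for all $(j,i)\neq(0,0)$.
\item For every $M\in\cB$, composition induces an isomorphism
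\[
\hom(P_6,NM)\xrightarrow{\ \sim\ }\bigoplus_i\hom(NM,M_i)^\vee\otimes V_6^i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f^{00}=0$. By \eqref{eq:blocks} and duality, the family $(f^{ji})$ is the same thing as a morphism
\[
A^\vee\longrightarrow\hom(P_3,P_2)\otimes A^\vee\otimes\hom(P_5,P_4).
\]
By composition and evaluation, this morphism defines a linear natural transformation
\[
A^\vee\otimes\hom(P_2,-)\otimes P_5\longrightarrow A^\vee\otimes\hom(P_3,-)\otimes P_4.
\]
Let $N$ be its fiber. Property (i) holds because $\hom(P_2,P_r)=\hom(P_3,P_r)=0$ for $r\geq4$. If we evaluate the transformation at $M_j$ and apply $\hom(-,M_i)$, we recover $f^{ji}$, by the description of composition after \eqref{eq:blocks}. This proves (ii).

For (iii), consider the natural map $\hom(P_6,X)\to\bigoplus_i\hom(X,M_i)^\vee\otimes V_6^i$. Both sides are exact and linear in $X$. The map is an isomorphism for $X=P_4$ and $X=P_5$ by \eqref{eq:blocks}, and hence for $X=NM$.
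\end{proof}

\begin{construction}\label{con:BN}
Let $\cB^N$ be the linear category of pairs $(M,\nu\colon NM[-1]\to M)$ with $M\in\cB$. Its morphism objects are
\[
\hom\big((M,\nu),(M',\nu')\big)=\fib\big(\hom(M,M')\to\hom(NM[-1],M')\big),
\]
where the map is $g\mapsto g\nu-\nu'\circ Ng[-1]$. In particular, $\cB^N$ is proper. This formula gives two adjunctions.
\begin{itemize}
\item Since $N^2=0$, the forgetful functor has the left adjoint $FM=(M\oplus NM[-1],\nu)$, where $\nu$ is the inclusion of the second summand.
\item The functor $\iota\colon\cB\to\cB^N$, $M\mapsto(M,0)$, has the left adjoint $\lambda(M,\nu)=\cofib\nu$. We have $\lambda\iota\simeq\id\oplus N$, and the counit is the first projection.
\end{itemize}
By Lemma \ref{lem:N}(i), we have $\hom(P_s,NP_r)=0$ for $r\geq s$: either $r\geq4$ and $NP_r=0$, or $s\leq3$ and $\hom(P_s,-)$ vanishes on $\bra{P_5,P_4}$. So $(FP_6,\dots,FP_2)$ is an exceptional collection. It is full because the forgetful functor is conservative.
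\end{construction}

\begin{lemma}\label{lem:lift}
For every $G\in\cB$ and every morphism $\theta\colon G\to NG$, there is a morphism $u\colon\widetilde G\to\iota G$ in $\cB^N$, together with an isomorphism $\lambda\widetilde G\cong G$, such that $\lambda u$ is $(\id,\theta)\colon G\to G\oplus NG$.
\end{lemma}

\begin{proof}
Let $\psi\colon\iota G\to\iota NG$ be adjoint to $(-\theta,\id)\colon\lambda\iota G=G\oplus NG\to NG$, and let $u$ be the fiber of $\psi$. Since $N^2=0$, the counit $\lambda\iota NG\to NG$ is an isomorphism, and it identifies $\lambda\psi$ with $(-\theta,\id)$. The fiber of this morphism is $(\id,\theta)$.
\end{proof}

\subsection{Cancelling the morphisms}

\begin{prop}\label{prop:key}
There are a proper category $\cD$ with a full exceptional collection $(\widetilde P_6,\dots,\widetilde P_1)$ and objects $E_0,E_1,\dots,E_6\in\cD$ such that
\[
\hom(\widetilde P_s,E_j)\cong V_s^j\quad\text{for all $s$ and $j$},
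\qquad
\hom(E_j,E_i)\cong I^{ji}\quad\text{for all }(j,i)\neq(0,0).
\]
\end{prop}

\begin{proof}
Set $G=G_1\oplus(B^\vee\otimes P_6)$ and $\alpha_j=(\mathrm{ev}_j,0)\colon V_1^j\otimes G\to M_j$. By \eqref{eq:corner},
\[
C^{ji}:=\hom(V_1^j\otimes G,M_i)=(H_1\bH_2)^{ji}\oplus(B\otimes b_{16}^{ji}).
\]
Let $p\colon C\to\widetilde T$ be the sum of the projection $H_1\bH_2\to T$ and the identity of $B\otimes b_{16}$. Put $Y=Y_1\oplus B^\vee$ and $y=y_1\oplus\id\colon G\to Y\otimes P_6$. By Lemmas \ref{lem:product}(ii) and \ref{lem:relative}(i), the composite
\[
\hom(V_1^j\otimes Y,V_6^i)\xrightarrow{\ y^*\ }C^{ji}\xrightarrow{\ p\ }\widetilde T^{ji}
\]
has a section for every $(j,i)\neq(0,0)$.

We use these sections to define a morphism $\theta\colon G\to NG$. Write $W^{ji}=\hom(NM_j,M_i)$. Since $NP_6=0$, we have $NG=\bigoplus_j(V_1^j)^\vee\otimes NM_j$, and Lemma \ref{lem:N}(iii) gives
\[
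\hom(Y\otimes P_6,NG)\cong\bigoplus_{j,i}\hom\big(W^{ji},\hom(V_1^j\otimes Y,V_6^i)\big).
\]
Here the $(j,i)$-component of a morphism $\theta_0\colon Y\otimes P_6\to NG$ is precomposition with $N\alpha_j\circ(V_1^j\otimes\theta_0)$. Choose $\theta_0$ so that, for $(j,i)\neq(0,0)$, this component is an isomorphism $W^{ji}\cong\widetilde T^{ji}$ from Lemma \ref{lem:N}(ii) followed by a section as above. Put $\theta=\theta_0y$, and let $w\colon W\to C$ be given by precomposition with $N\alpha_j\circ(V_1^j\otimes\theta)$. By construction,
\begin{equation}\label{eq:iso}
pw\colon W^{ji}\longrightarrow\widetilde T^{ji}\quad\text{is an isomorphism for }(j,i)\neq(0,0).
\end{equation}

Now, take $u\colon\widetilde G\to\iota G$ as in Lemma \ref{lem:lift}, and define
\[
\cD=\cB^N[\widetilde G],\qquad E_j=\big(V_1^j,\ \iota M_j,\ \iota\alpha_j\circ(V_1^j\otimes u)\big).
\]
The objects $\widetilde P_s=FP_s$ for $s\geq2$ and $\widetilde P_1=(\one,\widetilde G,\id)$ form a full exceptional collection, and $\hom(\widetilde P_s,E_j)=V_s^j$.

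It remains to compute $\hom(E_j,E_i)$ from \eqref{eq:comma}. By adjunction,
\[
\hom(\iota M_j,\iota M_i)=\bH_2^{ji}\oplus W^{ji},\qquad \hom(V_1^j\otimes\widetilde G,\iota M_i)=C^{ji}.
\]
By Lemma \ref{lem:lift}, the functor $\lambda$ takes the structure morphism of $E_j$ to
\[
\big(\alpha_j,\ N\alpha_j\circ(V_1^j\otimes\theta)\big)\colon V_1^j\otimes G\longrightarrow M_j\oplus NM_j.
\]
Therefore $\hom(E_j,E_i)[1]$ is the $(j,i)$-entry of the cofiber of a map
\[
H_1\oplus\bH_2\oplus W\longrightarrow C
\]
whose components are, up to sign, the two insertions of units into $H_1\bH_2$ and the map $w$.

Let $C'$ be the cofiber of $H_1\oplus\bH_2\to C$. The map $H_1\oplus\bH_2\to C$ factors through the pushout $H_1\sqcup_I\bH_2$, and the cofiber of $H_1\sqcup_I\bH_2\to C$ is $p\colon C\to\widetilde T$. The octahedral axiom gives a triangle
\[
I[1]\longrightarrow C'\longrightarrow\widetilde T
\]
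whose second map is induced by $p$. For $(j,i)\neq(0,0)$, the composite $W^{ji}\to C'^{ji}\to\widetilde T^{ji}$ is an isomorphism by \eqref{eq:iso}. Hence
\[
\hom(E_j,E_i)[1]\cong\cofib(W^{ji}\to C'^{ji})\cong I^{ji}[1].\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:existence}
In the notation of Proposition \ref{prop:key}, the objects $E_1,\dots,E_6$ are exceptional and mutually orthogonal. Their right orthogonal $\cP_K\subset\cD$ is a phantom, and $\Supp\cP_K=\supp K$.
\end{theorem}

\begin{proof}
The first claim follows from Proposition \ref{prop:key} and Notation \ref{not:basic}(v). Thus $\cD=\bra{\cP_K,E_1,\dots,E_6}$. Both $\cD$ and $\cP_K$ are smooth and proper by Lemma \ref{lem:smooth}.

The functors $\hom(\widetilde P_s,-)$ induce an isomorphism $\mot(\cD)\to\mot(\cC)^{\oplus6}$, because their matrix on the full collection $(\widetilde P_r)$ is unitriangular. Their matrix on $E_1,\dots,E_6$ has entries $[V_s^j]\in K_0(\cC)$, and this is the identity matrix since $[U]=0$. Hence the inclusion of $\bra{E_1,\dots,E_6}$ in $\cD$ induces an isomorphism of motives, and $\mot(\cP_K)=0$ by \eqref{eq:additive}.

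We have $E_0\in\cP_K$ and $\hom(\widetilde P_1,E_0)=U$. By \eqref{eq:supp}, this gives $\supp K=\supp U\subset\Supp\cP_K$.

Conversely, let $\mathfrak a$ be the thick $\otimes$-ideal generated by $K$, and take $x\in\cP_K$. Let $(S_s)$ be the collection dual to $(\widetilde P_s)$, as in Notation \ref{not:basic}(vi). For $1\leq j\leq6$, the object $\hom(E_j,x)=0$ has a finite filtration with graded pieces $(V_s^j)^\vee\otimes\hom(S_s,x)$. The pieces with $s\neq j$ are multiples of $U$, so they lie in $\mathfrak a$. Hence the remaining piece lies in $\mathfrak a$, and so does its summand $\hom(S_j,x)$. Since the $S_j$ generate $\cD$, we get $\hom(x',x)\in\mathfrak a$ for all $x'\in\cD$. Thus $\Supp\cP_K\subset\supp K$.
\end{proof}

\section{Thick classes over various bases}\label{sec:applications}

\subsection{Classification and reconstruction of the Balmer spectrum}

For a thick class $\mathfrak T$, put $\Supp\mathfrak T=\bigcup_{\cT\in\mathfrak T}\Supp\cT$. For a Thomason subset $Z\subset\Spc\cC$, let $\mathfrak P_Z$ be the class of phantoms with support contained in $Z$. It is thick by \eqref{eq:additive}.

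\begin{theorem}\label{thm:main}
The maps $\mathfrak T\mapsto\Supp\mathfrak T$ and $Z\mapsto\mathfrak P_Z$ are mutually inverse, inclusion-preserving bijections between the thick classes of phantoms and the Thomason subsets of $\Spc\cC$.
\end{theorem}

\begin{proof}
The set $\Supp\mathfrak T$ is a union of supports of objects of $\cC$, so it is Thomason. Conversely, a Thomason subset $Z$ is a union of sets $\supp K$. The corresponding phantoms $\cP_K$ of Theorem \ref{thm:existence} belong to $\mathfrak P_Z$, so $\Supp\mathfrak P_Z=Z$.

Let $\mathfrak T$ be a thick class of phantoms, and put $Z=\Supp\mathfrak T$. Clearly $\mathfrak T\subset\mathfrak P_Z$. Take $\cP\in\mathfrak P_Z$ with a generator $G$. By Notation \ref{not:basic}(i), $\hom(G,G)$ lies in the thick $\otimes$-ideal generated by the morphism objects of the members of $\mathfrak T$. Finitely many members $\cQ_1,\dots,\cQ_m$ suffice for this. Their product $\cQ$ belongs to $\mathfrak T$, and $\Supp\cP\subset\Supp\cQ$. Since $\mot(\cP)=0$, Theorem \ref{thm:embedding} gives $\cP\in\mathfrak T$.
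\end{proof}

Call a thick class $\mathfrak T$ of phantoms \textbf{prime} if it does not contain all phantoms and if, for thick classes of phantoms, $\mathfrak T_1\cap\mathfrak T_2\subset\mathfrak T$ implies $\mathfrak T_1\subset\mathfrak T$ or $\mathfrak T_2\subset\mathfrak T$. We topologize the set of prime classes by taking the sets $\{\mathfrak T\mid\cP\notin\mathfrak T\}$, for phantoms $\cP$, as a basis of closed sets.

\begin{corollary}\label{cor:reconstruction}
The map $x\mapsto\{\text{phantoms }\cP\mid x\notin\Supp\cP\}$ is a homeomorphism from $\Spc\cC$ onto the space of prime classes.
\end{corollary}

\begin{proof}
The Thomason subsets are the open sets of the Hochster dual of $\Spc\cC$, which is a sober space (cf.\ \cite{KP17}). So the prime elements of their lattice are exactly the sets $Z_x$ for $x\in\Spc\cC$, where $Z_x$ is the largest Thomason subset not containing $x$, and $Z_x$ determines $x$. By Theorem \ref{thm:main}, the stated map is a bijection. It identifies the basic closed set attached to $\cP$ with $\Supp\cP$. By Theorem \ref{thm:existence}, these are exactly the sets $\supp K$, which form a basis of closed sets of $\Spc\cC$.
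\end{proof}

\begin{example}\label{ex:bases}\
\begin{enumerate}
\item If $\cC=\Perf k$ for a field $k$, then $\Spc\cC$ is a point. By Theorem \ref{thm:embedding}, every phantom is a semiorthogonal component of a $\cB$-tower for every nonzero smooth and proper $\cB$.
\item If $\cC=\Perf S$ for a noetherian scheme $S$, then thick classes of phantoms correspond to specialization closed subsets of $S$, by \cite{Tho97}. The underlying space of $S$ is recovered by Corollary \ref{cor:reconstruction}.
\item If $\cC$ is the stable category of finite-dimensional modules over a finite group $\Gamma$ and a field $k$, then thick classes of phantoms correspond to specialization closed subsets of $\operatorname{Proj}\mathrm H^\bullet(\Gamma,k)$, by \cite{BCR97,Bal05}.
\end{enumerate}
\end{example}

\subsection{Smooth and proper ring spectra}

Let $\cC$ be the category of finite $p$-local spectra. The \textbf{type} of such a spectrum is the least $n$ for which its $n$-th Morava $K$-theory is nonzero, and the zero spectrum has type $\infty$. By \cite{HS98}, the thick subcategories of $\cC$ are those consisting of the spectra of type at least $n$, for $0\leq n\leq\infty$. They are $\otimes$-ideals, and they are distinct by \cite{Mit85}. We define the type of a smooth and proper category to be the type of the endomorphism ring spectrum of a generator. It depends only on the support.

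\begin{corollary}\label{cor:sphere}
Over the $p$-local sphere spectrum, the following assertions hold:
\begin{enumerate}
\item For every integer $n\geq0$, there is a smooth and proper $\mathbb E_1$-algebra $\Lambda_n$ of type exactly $n$ with $K(\Lambda_n)\simeq0$ and $\mathrm{THH}(\Lambda_n)\simeq0$.
\item The thick classes of phantoms are the classes of phantoms of type at least $n$, for $0\leq n\leq\infty$, and these classes are distinct.
\item A phantom $\cP$ is a semiorthogonal component of a $\cB$-tower, where $\cB$ is smooth and proper, if and only if the type of $\cP$ is at least the type of $\cB$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (ii) and (iii) are Theorems \ref{thm:main} and \ref{thm:embedding}. For (i), apply Theorem \ref{thm:existence} to a finite spectrum of type $n$, and let $\Lambda_n$ be the endomorphism algebra of a generator of the resulting phantom. By additivity, the map induced by an endofunctor on the homotopy groups of $K$ or $\mathrm{THH}$ depends only on its class in the Grothendieck group of endofunctors. The identity has class zero, so these homotopy groups vanish.
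\end{proof}

\subsection{Realization on smooth projective schemes}

Finally, let $\cC=\Perf R$, where $R$ is a commutative noetherian ring with connected spectrum. We show that the phantoms $\cP_K$ are geometric. Over a field, the realization of exceptional collections on iterated projective bundles is due to Orlov \cite{Orl16}, and the following is a relative version of his argument.

\begin{prop}\label{prop:geometric}
Let $\cD$ be a proper $R$-linear category with a full exceptional collection. Then there are an iterated projective bundle $X$ over $\Spec R$ and a semiorthogonal decomposition $\Perf X=\bra{F_1,\dots,F_m,\cD}$ in which the $F_k$ are exceptional over $R$.
\end{prop}

\begin{proof}
We first record how to map out of a one-point extension. Let $\Phi\colon\cB\to\cT$ be fully faithful, and let $Q\in\cT$ be exceptional with $\hom(Q,\Phi\cB)=0$. Suppose that a morphism $\Phi G\to Q$ induces an isomorphism on $\hom(\Phi M,-)$ for every $M\in\cB$. Then
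\begin{equation}\label{eq:pushout}
\cB[G]\longrightarrow\cT,\qquad(V,M,\alpha)\longmapsto\Phi M\sqcup_{V\otimes\Phi G}(V\otimes Q)
\end{equation}
extends $\Phi$ and sends $(\one,G,\id)$ to $Q$. It is fully faithful on these generators, and hence it is fully faithful.

We show by induction on the length of the collection that $\cD$ embeds in some $\Perf X$ in such a way that its collection is part of a full one. The proposition then follows by mutating the other objects to the left. For length zero, take $X=\Spec R$. In general, let $\cB\subset\cD$ be generated by all members but the last, and let $G$ be the image of the last member under the right adjoint of the inclusion of $\cB$. By \eqref{eq:pushout}, we have $\cD\simeq\cB[G]$. By induction, we may assume that $\cB\subset\Perf X$.

Represent $G$ by a complex of vector bundles in degrees $[a,b]$. Suppose that $a<b$. On $X\times\mathbb P^1$, let $G'$ be the cofiber of the composite
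\[
G^b\boxtimes\mathcal O(-1)^{\oplus2}[-b]\longrightarrow G^b\boxtimes\mathcal O[-b]\longrightarrow G\boxtimes\mathcal O.
\]
The last differential of $G'$ is surjective, so $G'$ is represented by vector bundles in degrees $[a,b-1]$. Moreover, $G\boxtimes\mathcal O\to G'$ induces an isomorphism on morphisms from objects pulled back from $X$. Repeating this step and replacing $X$ by its product with copies of $\mathbb P^1$, we obtain a vector bundle $\mathcal E$ and a morphism $G\to\mathcal E[-a]$ that induces an isomorphism on $\hom(M,-)$ for all $M\in\cB$. After adding $\mathcal O(-1)^{\oplus2}$ from one more factor, we may assume that $\mathcal E$ has rank at least $2$.

Let $\pi\colon X'=\operatorname{Proj}\operatorname{Sym}\mathcal E\to X$. We have $\mathrm R\pi_*\mathcal O(1)=\mathcal E$ and $\mathrm R\pi_*\mathcal O(-1)=0$. So \eqref{eq:pushout} applies to $\Phi=\pi^*$ and $Q=\mathcal O(1)[-a]$, and it embeds $\cD$ in $\Perf X'$. Consider the projective bundle decomposition
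\[
\Perf X'=\bra{\pi^*\Perf X,\ \pi^*\Perf X\otimes\mathcal O(1),\ \dots}.
\]
The first component has a full exceptional collection containing that of $\cB$. Every component has a full exceptional collection of line bundles, and for the second component we can choose one containing $\mathcal O(1)$. This completes the induction.
\end{proof}

\begin{corollary}\label{cor:geometric}
For every closed subset $Z\subset\Spec R$, there are a smooth projective $R$-scheme $X$ and an exceptional collection on $X$ over $R$ whose restriction to the fiber $X_x$ is full if and only if $x\notin Z$.
\end{corollary}

\begin{proof}
Let $K$ be a Koszul complex with support $Z$, and apply Proposition \ref{prop:geometric} to the category $\cD$ of Proposition \ref{prop:key}. Consider the collection $(F_1,\dots,F_m,E_1,\dots,E_6)$. Morphism complexes commute with derived restriction to the fibers.

If $x\in Z$, then $E_0|_{X_x}\neq0$, because $\hom(\widetilde P_1,E_0)=U$ has support $Z$. This object is left orthogonal to the whole collection, so the collection is not full on $X_x$.

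If $x\notin Z$, then every object of $\cP_K$ restricts to zero on $X_x$, since its endomorphism complex is supported on $Z$. The restrictions of perfect complexes on $X$ generate $\Perf X_x$, so the restricted collection is full.
\end{proof}

\begin{remark}
The collection in Corollary \ref{cor:geometric} and its orthogonal form an $R$-linear semiorthogonal decomposition that is nontrivial exactly over $Z$. When $Z$ is not open, this contradicts the openness of nontriviality conjectured in \cite{BOR}. For $R=\mathbb Z$, the set $Z$ can be any finite set of primes.
\end{remark}

Theorem \ref{thm:embedding} reduces the classification of all thick classes to knowing which pairs of a support and a motive occur. Theorem \ref{thm:existence} settles this for the zero motive. We do not know the answer in general, even in the following case.

\begin{question}
Is every smooth and proper category of positive type over the $p$-local sphere spectrum a phantom?
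\end{question}

\begin{thebibliography}{BGKS15}

\bibitem[AK25]{AK25} V.~Alexeev and A.~Kuznetsov, \emph{Augmentations, reduced ideal point gluings and compact type degenerations of curves}, preprint, 2025.

\bibitem[Bal05]{Bal05} P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. \textbf{588} (2005), 149--168.

\bibitem[BOR]{BOR} P.~Belmans, S.~Okawa and A.~T.~Ricolfi, \emph{Moduli spaces of semiorthogonal decompositions in families}, arXiv:2002.03303.

\bibitem[BCR97]{BCR97} D.~Benson, J.~Carlson and J.~Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. \textbf{153} (1997), 59--80.

\bibitem[BGKS15]{BGKS15} C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Katzarkov and P.~Sosna, \emph{Determinantal Barlow surfaces and phantom categories}, J. Eur. Math. Soc. \textbf{17} (2015), 1569--1592.

\bibitem[Bon89]{Bon89} A.~Bondal, \emph{Representations of associative algebras and coherent sheaves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989), 25--44.

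\bibitem[CP96]{CP96} J.~Carlson and C.~Peng, \emph{Relative projectivity and ideals in cohomology rings}, J. Algebra \textbf{183} (1996), 929--948.

\bibitem[Efi23]{Efi23} A.~I.~Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint, 2023.

\bibitem[GO13]{GO13} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES \textbf{117} (2013), 329--349.

\bibitem[HS98]{HS98} M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem[HSS17]{HSS17} M.~Hoyois, S.~Scherotzke and N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. \textbf{309} (2017), 97--154.

\bibitem[KP17]{KP17} J.~Kock and W.~Pitsch, \emph{Hochster duality in derived categories and point-free reconstruction of schemes}, Trans. Amer. Math. Soc. \textbf{369} (2017), 223--261.

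\bibitem[Kra24]{Kra24} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem[LS26]{LS26} Y.~Liu and Y.~Shen, \emph{Phantom categories on 3-vertex directed DG quivers}, arXiv:2609.27191.

\bibitem[LS14]{LS14} V.~Lunts and O.~Schn\"urer, \emph{Smoothness of equivariant derived categories}, Proc. Lond. Math. Soc. \textbf{108} (2014), 1226--1276.

\bibitem[MXY26]{MXY26} S.~Ma, Y.~Xiong and S.~Yang, \emph{Echoes of phantoms on rational surfaces}, arXiv:2608.11796.

\bibitem[Mat21]{Mat21} H.~Matsui, \emph{Prime thick subcategories and spectra of derived and singularity categories of noetherian schemes}, Pacific J. Math. \textbf{313} (2021), 433--457.

\bibitem[Mit85]{Mit85} S.~Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology \textbf{24} (1985), 227--246.

\bibitem[Orl16]{Orl16} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

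\bibitem[Tho97]{Tho97} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997), 1--27.

\end{thebibliography}

\end{document}
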